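\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbf R}
\newcommand{\res}{\mathord{\restriction}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\tip}{tip}

\title[Todor\v{c}evi\'c's partition relation]{Todor\v{c}evi\'c's partition relation at successors of uncountable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using two supercompact cardinals, we obtain a model with an uncountable cardinal $\kappa$ such that $\kappa^+\to(\kappa^+,\kappa^{\omega+1}+1)^2$. This is a strong form of Souslin's Hypothesis at $\kappa^+$. The ordinal $\kappa^{\omega+1}+1$ cannot be raised for any uncountable $\kappa$, so it marks the exact extent to which Todor\v{c}evi\'c's theorem on $\omega_1\to(\omega_1,\alpha)^2$ can hold at a higher successor cardinal.
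\end{abstract}

\maketitle

\section{Introduction}

Souslin's Hypothesis at $\kappa^+$ says that every tree of size $\kappa^+$ has a chain or an antichain of size $\kappa^+$. We study its strengthenings from trees to arbitrary graphs.

\begin{definition}
For an ordinal $\alpha$ and $m<\omega$, the relation $\kappa^+\to(\kappa^+,(\alpha)_m)^2$ says that every $c:[\kappa^+]^2\to m+1$ has a homogeneous set of size $\kappa^+$ in colour $0$, or a homogeneous set of order type $\alpha$ in another colour. When $m=1$ we write $\kappa^+\to(\kappa^+,\alpha)^2$. It says that every graph on $\kappa^+$ has an independent set of size $\kappa^+$ or a clique of order type $\alpha$.
\end{definition}

The expressions $\kappa^n$, $\kappa^\omega$ and $\kappa^{\omega+1}$ always denote ordinal powers.

Suppose $\kappa^{<\kappa}=\kappa$. Erd\H{o}s and Rado proved $\kappa^+\to(\kappa^+,\kappa+1)^2$ (see \cite{EHMR}). The relation with $\kappa+2$ fails if $2^\kappa=\kappa^+$, by Hajnal \cite{Ha}, and more generally under the stick principle \cite{CGW}. Raghavan and Todor\v{c}evi\'c \cite{RT} showed that it also fails if there is a $\kappa^+$-Souslin tree. Thus every positive relation beyond $\kappa+1$ implies Souslin's Hypothesis at $\kappa^+$.

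For $\kappa=\omega$ all of these relations can hold. Todor\v{c}evi\'c \cite{To} proved the consistency of $\omega_1\to(\omega_1,\alpha)^2$ for all $\alpha<\omega_1$. At higher cardinals, the work on the Souslin problem has centred on trees. Laver and Shelah \cite{LS} obtained Souslin's Hypothesis at $\aleph_2$ together with CH, and Asper\'o and Golshani \cite{AG} take up the problem of combining it with GCH. On the side of the partition calculus, Baumgartner, Hajnal and Todor\v{c}evi\'c \cite{BHT} and Foreman and Hajnal \cite{FH} proved relations in which all goals are ordinals below $\kappa^+$. In \cite{RT} it is asked when the Erd\H{o}s--Rado relation can be improved by one point, and when $\kappa^+\to(\kappa^+,\alpha)^2$ can hold for all $\alpha<\kappa^+$. We have not found in the literature a model of $\kappa^+\to(\kappa^+,\kappa+2)^2$ with $\kappa$ uncountable.

Our main result is the following.

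\begin{theorem}\label{main}
Suppose $\kappa<\lambda$, $\kappa$ is supercompact, $\lambda$ is $\lambda^+$-supercompact, and $2^\lambda=\lambda^+$. Then in some set-generic extension $\kappa$ is supercompact, $\lambda=\kappa^+$, and
$$\kappa^+\to(\kappa^+,(\kappa^{\omega+1}+1)_m)^2\quad\text{for all }m<\omega.$$
\end{theorem}

To show that its ordinal is the right one, we also prove a bound in ZFC.

\begin{theorem}\label{bound}
$\kappa^+\nrightarrow(\kappa^+,\kappa^{\omega+1}+2)^2$ for every uncountable cardinal $\kappa$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In the model of Theorem \ref{main}, $\kappa^+\to(\kappa^+,\alpha)^2$ holds if and only if $\alpha\le\kappa^{\omega+1}+1$. The relation can hold for all $\alpha<\kappa^+$ only when $\kappa=\omega$.
\item By Hajnal's theorem, $2^\kappa>\kappa^+$ in this model. Our results therefore do not bear on the GCH problem of \cite{AG}, and they use no theorem of that paper.
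\item The hypothesis of Theorem \ref{main} is consistent relative to two supercompact cardinals \cite{Me}. We do not claim that it is optimal.
\end{enumerate}
\end{remark}

Here is an outline of the construction. We collapse $\lambda$ to $\kappa^+$ and then iterate for $\lambda^+$ stages. Each stage considers a graph on $\lambda$. Suppose that, hereditarily, the initial segments of some stationary set can be covered by fewer than $\kappa$ neighbourhoods. Then a measure on $\kappa$ yields a clique of type $\kappa^{\omega+1}+1$. Otherwise we add an independent set of size $\lambda$, by approximations of size less than $\kappa$.

The difficulty is to preserve $\lambda$ at limit stages. There is no general preservation theorem to appeal to (see \cite[Appendix, \S3]{Sh}), and the separation argument of \cite{LS} is specific to trees. We attach every point of a condition to an elementary submodel, and require the point to belong to all clubs in that model. To amalgamate a condition with its reflection, we treat the points of the reflection one at a time, in increasing order of height. Each step uses the induction hypothesis for a shorter iteration, and may create new points to be treated. The process nevertheless stops, by the pressing down lemma.

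Several ingredients come from earlier work. Models as side conditions, including the use of isomorphic models to keep a chain condition, are due to Todor\v{c}evi\'c. Models that are active on part of an iteration appear in Asper\'o and Mota \cite{AM}, and we copy information between twin models in the spirit of \cite{AG}. Our models are those of Magidor's characterization of supercompactness, used as side conditions in \cite{MV}. Strong genericity is due to Mitchell \cite{Mi}. A recent iteration with uncountable side conditions, for a different problem, is in Krueger \cite{Kr}. The construction of cliques by reflection follows the tradition of \cite{BHT} and \cite{FH}.

Section \ref{models} introduces the models and Section \ref{forcing} the forcing. Section \ref{preservation}, the longest one, shows that $\lambda$ is preserved. Theorems \ref{main} and \ref{bound} are proved in Sections \ref{completing} and \ref{optimal}.

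\section{Models and twins}\label{models}

Fix $\kappa$ and $\lambda$ as in Theorem \ref{main}. By Laver's theorem \cite{La}, we may assume that $\kappa$ remains supercompact after any ${<}\kappa$-directed closed forcing. The preparation has size $\kappa$, so it does not affect the assumptions on $\lambda$. We call a set \emph{small} if its size is less than $\kappa$. Let $H=H(\lambda^+)$ and fix a well-order $<^*$ of $H$.

\begin{definition}
A \emph{model} is an $M\prec(H,\in,<^*,\kappa)$ such that $\delta_M=M\cap\lambda$ is an ordinal below $\lambda$ and the transitive collapse $\pi_M$ maps $M$ onto $H(\delta_M^+)$. We call $\delta_M$ the \emph{height} of $M$. For models $M$, $M'$ of the same height, let $\Psi_{M,M'}=\pi_{M'}^{-1}\circ\pi_M$.
\end{definition}

\begin{lemma}\label{modelfacts}
Let $M$ be a model of height $\delta$.
\begin{enumerate}
\item $\delta>\kappa$ is inaccessible, $V_\delta\subseteq M$, and $|M|<\lambda$. The model $M$ is closed under sequences of length less than $\delta$, and its members of size less than $\lambda$ are subsets of it.
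\item Every $\delta$-sequence of members of $M$ is an initial segment of a $\lambda$-sequence that belongs to $M$.
\item If $M'$ is a model of height $\delta$, then $\pi_M$ and $\pi_{M'}$ agree on $M\cap M'$. If $\beta\in M\cap M'$ is an ordinal, then $M\cap\beta=M'\cap\beta$, and this set has size at most $\delta$.
\item For every structure $\mathfrak A$ on $H$ in a countable language and every $a\in H$, there is a model $N\prec\mathfrak A$ with $a\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\pi_M(\lambda)=\delta$. If $\langle a_i: i<\nu\rangle$ is a sequence in $M$ and $\nu\le\delta$, then $\langle\pi_M(a_i):i<\nu\rangle\in H(\delta^+)$. Its preimage gives (2) and the closure in (1). The rest of (1) is elementarity, together with $|M|=2^\delta$.

For (3), let $a\in M\cap M'$, and let $g$ be the $<^*$-least map from $\lambda$ onto the transitive closure of $\{a\}$. Both models meet that transitive closure in $g[\delta]$.

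For (4), let $j$ witness that $\lambda$ is $\lambda^+$-supercompact. As $|H|=\lambda^+$, the target of $j$ contains $j[H]$, and there $j[H]$ is as required for $j(\mathfrak A)$ and $j(a)$.
\end{proof}

\section{Definition of the forcing and its basic properties}\label{forcing}

The following notions will be used in extensions in which $\lambda=\kappa^+$.

\begin{definition}
A \emph{mapping} is a sequence $A=\langle A_y:y<\lambda\rangle$ with $A_y\subseteq y$. Given $A$ and $Y\subseteq\lambda$, a set $X\subseteq\lambda$ is \emph{$Y$-covered} if for every $\gamma<\lambda$ there is a small $b\subseteq Y\setminus\gamma$ such that $X\cap\gamma\subseteq\bigcup_{y\in b}A_y$. The pair $(A,Y)$ is \emph{suitable} if $Y$ is stationary and no stationary subset of $Y$ is $Y$-covered.
\end{definition}

The \emph{trivial pair}, with $Y=\lambda$ and every $A_y$ empty, is suitable. Fix $\Gamma:\lambda^+\to H$ taking each value cofinally often. We define by recursion posets $\PP_\alpha\subseteq H$ for $\alpha\le\lambda^+$, and names $\dot A^\beta$, $\dot Y^\beta$ and structures $\mathfrak A_\beta$ for $\beta<\lambda^+$.

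Suppose $\PP_\beta$ has been defined. It will have the $\lambda^+$-chain condition, so we may choose $\PP_\beta$-names $\dot A^\beta,\dot Y^\beta\in H$ for which the following is forced. If $\lambda=\kappa^+$, and $\Gamma(\beta)$ is a $\PP_\beta$-name whose value $A$ is the first member of some suitable pair, then $(\dot A^\beta,\dot Y^\beta)$ is a suitable pair with first member $A$. Otherwise it is the trivial pair.

Let $\mathfrak A_\beta=(H,\in,<^*,\kappa,\beta,\Phi_\beta)$. Here $\Phi_\beta\subseteq(\beta+1)\times H$ has as its $\xi$-th section a canonical code for $\PP_\xi$, its order, the names $\dot A^\xi$ and $\dot Y^\xi$, and the forcing relation of $\PP_\xi$ for statements about $H(\lambda^+)$ with names in $H$.

A \emph{$\beta$-model} is a model $M\prec\mathfrak A_\beta$. Its \emph{$\beta$-type} is the transitive collapse of the corresponding substructure, which is an element of $V_\lambda$. Two $\beta$-models of the same $\beta$-type are \emph{$\beta$-twins}. If $M$ is a $\beta$-model and $\xi\in M\cap\beta$, then $M$ is a $\xi$-model. By Lemma \ref{modelfacts}(3), its $\beta$-twins are also its $\xi$-twins.

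\begin{definition}\label{condition}
A condition in $\PP_\alpha$ is a pair $p=(c_p,f_p)$. Here $c_p$ is in the L\'evy collapse $\Col(\kappa,{<}\lambda)$, and $f_p$ is a function into $\lambda\cup\{*\}$. The domain of $f_p$ consists of pairs $(\beta,M)$, with $\beta<\alpha$ and $M$ a $\beta$-model. We call these pairs the \emph{nodes} of $p$, and their values \emph{labels}. Let $p\res\beta$ be the result of deleting the nodes with first coordinate at least $\beta$. We require $p\res\beta\in\PP_\beta$ for all $\beta<\alpha$, together with the following.
\begin{enumerate}
\item The set of models occurring in the nodes is small.
\item If $(\beta,M)$ and $(\beta,M')$ are nodes of the same height, then $M$ and $M'$ are $\beta$-twins, and the two nodes have the same label.
\item If $(\beta,M)$ and $(\beta,M')$ are nodes and $\delta_M<\delta_{M'}$, then there is a node $(\beta,M'')$ of height $\delta_{M'}$ with $M\in M''$. Moreover, the label of $(\beta,M)$ is either $*$ or less than $\delta_{M'}$.
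\item If $(\beta,M)$ is a node and $\xi\in M\cap\beta$, then $(\xi,M)$ is a node with label $*$.
\item If $f_p(\beta,M)=x\ne*$, then $x\ge\delta_M$, and $p\res\beta$ forces that $x$ belongs to $\dot Y^\beta$ and to every club of $\lambda$ in $M[\dot G_\beta]$.
\end{enumerate}
In the situation of (5) we call $(\beta,x)$ a \emph{point} of $p$, of \emph{height} $\delta_M$. Let $X^p_\beta$ be the set of $x$ such that $(\beta,x)$ is a point of $p$.

We put $q\le p$ if $c_p\subseteq c_q$, $f_p\subseteq f_q$, and
$$q\res\beta\Vdash x\notin\dot A^\beta_y\quad\text{whenever }\beta<\alpha,\ x\in X^q_\beta\setminus X^p_\beta\text{ and }y\in X^p_\beta.$$
\end{definition}

Inclusions and unions of conditions are understood componentwise. The height of a point is well defined by (3) and (5). By (1) and (4), the set of points of a condition is small. Every condition has size less than $\lambda$, and $\PP_{\lambda^+}=\bigcup_{\alpha<\lambda^+}\PP_\alpha$.

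\subsection{Basic properties}

The \emph{stem of $p$ at $\beta$} is the set of pairs consisting of the $\beta$-type of $M$ and $f_p(\beta,M)$, for the nodes $(\beta,M)$ of $p$. The \emph{stem} of $p$ consists of $c_p$ and these sets, indexed by the $\beta$ at which $p$ has a node. Given an $\alpha$-model $N$, we call $p\in\PP_\alpha$ \emph{$N$-marked} if $(\beta,N)$ is a node of $p$ with label $*$ for every $\beta\in N\cap\alpha$.

\begin{lemma}\label{basic}
Let $\alpha\le\lambda^+$.
\begin{enumerate}
\item If $\beta<\alpha$, $p\in\PP_\alpha$, and $p'\le p\res\beta$ in $\PP_\beta$, then $p'\cup p$ is a common extension of $p'$ and $p$. Hence $\PP_\beta$ is a complete suborder of $\PP_\alpha$.
\item The union of a small directed set of conditions is a lower bound for it.
\item Suppose $c_p=c_q$, and $p$ and $q$ have the same stem at every $\beta$ at which both have a node. Then $p\cup q$ extends $p$ and $q$.
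\item $\PP_\alpha$ has the $\lambda^+$-chain condition. If $N$ is an $\alpha$-model, then the antichains of $\PP_\alpha\cap N$ have size at most $\delta_N$.
\item If $N$ is an $\alpha$-model, then every $p\in\PP_\alpha\cap N$ has an $N$-marked extension.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1)--(3), clauses (1)--(4) of Definition \ref{condition} are immediate for the union. Clause (5) and the requirements of the order follow by induction on the coordinate, since forced statements pass to extensions. In (3), neither condition acquires a new point at a coordinate at which it has a node.

The first part of (4) follows from (3) by a $\Delta$-system argument, since there are only $\lambda$ possible stems on a given set of fewer than $\lambda$ coordinates. For the second part, the stem of a condition in $N$ is determined by an element of $V_{\delta_N}$ and a subset of $(N\cap\alpha)\times V_{\delta_N}$ of size less than $\delta_N$. There are only $\delta_N$ such stems, and by elementarity, compatibility in $\PP_\alpha\cap N$ agrees with compatibility in $\PP_\alpha$.

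For (5), add the nodes $(\beta,N)$ for $\beta\in N\cap\alpha$, with label $*$. All nodes and labels of $p$ belong to $N$.
\end{proof}

In particular, every $\PP_\alpha$ is ${<}\kappa$-directed closed, and it collapses the cardinals between $\kappa$ and $\lambda$.

\section{The preservation of $\lambda$}\label{preservation}

\begin{lemma}\label{generic}
The following holds for every $\alpha<\lambda^+$.
\begin{itemize}
\item[$(*)_\alpha$] If $N$ is an $\alpha$-model, then every $N$-marked condition forces that $\dot G_\alpha\cap N$ is a $V$-generic filter on $\PP_\alpha\cap N$.
\end{itemize}
\end{lemma}

We first record what $(*)_\beta$ gives. Let $N$ be a $\beta$-model, and let $G\subseteq\PP_\beta$ be a generic filter that contains an $N$-marked condition. If an antichain in $N$ meets $G$, then it does so inside $N$. Hence $N[G]\cap\lambda=\delta_N$. Also, $N[G]\prec H(\lambda^+)^{V[G]}$, by the choice of $\mathfrak A_\beta$ and the $\lambda^+$-chain condition. By Lemmas \ref{modelfacts}(4) and \ref{basic}(5), $\PP_\beta$ forces $\lambda=\kappa^+$. It therefore forces that $(\dot A^\beta,\dot Y^\beta)$ is suitable.

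\begin{lemma}\label{twins}
Assume $(*)_\beta$. Let $N$ and $N'$ be $\beta$-twins, and let $G\subseteq\PP_\beta$ be a generic filter containing a condition that is both $N$-marked and $N'$-marked. Then $\Psi_{N,N'}[G\cap N]=G\cap N'$. In particular, if $\dot C\in N$ names a subset of $\lambda$, then the values of $\dot C$ and $\Psi_{N,N'}(\dot C)$ agree below $\delta_N$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_{N,N'}$. Both $G\cap N$ and $\Psi^{-1}[G\cap N']$ are generic filters on $\PP_\beta\cap N$. So it suffices to show that $p$ and $\Psi^{-1}(p')$ are compatible whenever $p\in G\cap N$ and $p'\in G\cap N'$.

Since $N\cap\beta=N'\cap\beta$, the stem $s$ of $p$ belongs to $N\cap N'$. Consider the conditions that either have a stem including $s$ or have no such extension. They form a dense set definable in $N'$, so $G$ meets this set inside $N'$. The second alternative is excluded by $p\in G$. Thus some extension of $p'$ in $G\cap N'$ has a stem including $s$.

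Alternate between $N$ and $N'$ for $\omega$ steps. The resulting sequences are in $V$, and their unions are conditions $p_\omega\le p$ in $N$ and $p'_\omega\le p'$ in $N'$ with the same stem. The map $\Psi$ fixes this stem, so $p_\omega$ and $\Psi^{-1}(p'_\omega)$ are compatible by Lemma \ref{basic}(3).
\end{proof}

Let $N$ be an $\alpha$-model of height $\delta$, and let $r\in\PP_\alpha$ be $N$-marked. For $\beta\in N\cap\alpha$, let $\mathcal T_\beta$ be the set of $N'$ such that $(\beta,N')$ is a node of $r$ of height $\delta$. Call a node $(\beta,M)$ of $r$ \emph{low} if $\beta\in N$ and $\delta_M<\delta$. In that case $M$ belongs to some $N'\in\mathcal T_\beta$, and we put $\sigma M=\Psi_{N',N}(M)$. This is a $\beta$-twin of $M$. By Lemma \ref{modelfacts}(3), it depends neither on $N'$ nor on $\beta$.

The \emph{shadow} $\sigma(r)$ consists of $c_r\cap V_\delta$ and the nodes $(\beta,\sigma M)$, labelled by $f_r(\beta,M)$, for the low nodes $(\beta,M)$ of $r$. It belongs to $N$ and satisfies clauses (1)--(4) of Definition \ref{condition}. For (3), if $M\in M''$ are the models of two low nodes at $\beta$, compute both $\sigma M$ and $\sigma M''$ from one $N'$ containing $M''$. For (4), note that $\sigma M\cap\beta=M\cap\beta\subseteq N$.

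We say that $r$ \emph{settles} a pair $(\beta,x)$ if either $x\in X^r_\beta$, or $r\res\beta$ forces $x\notin\dot A^\beta_y$ for all $y\in X^r_\beta$.

\begin{lemma}\label{amalgam}
Assume $(*)_\beta$ for all $\beta<\alpha$, and let $N$ and $r$ be as above.
\begin{enumerate}
\item $r$ has an extension that includes $\sigma(r)$ and has the same points as $r$.
\item If $p\in\PP_\alpha\cap N$, $\sigma(r)\subseteq p$, and $r$ settles every point of $p$, then $p$ and $r$ are compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\sigma(r)$ in case (1), and $w=p$ in case (2). Form $s$ by adding to $r\cup w$ all \emph{copies} $(\beta,\Psi_{N,N'}(M))$, where $(\beta,M)$ is a node of $w$ and $N'\in\mathcal T_\beta$. A copy receives the label of the node from which it comes. Every low node of $r$ is a copy, with the correct label. So the nodes of $s$ of height below $\delta$ at coordinates in $N$ are exactly the copies. All other nodes of $s$ are nodes of $r$.

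Clauses (1) and (2) of Definition \ref{condition} are clear for $s$. Consider clause (3) for a copy made by $N'$. At heights below $\delta$, transport the witnesses from $w$. At height $\delta$ use $N'$, and above $\delta$ use the witnesses for $N'$ in $r$. Clause (4) holds because $\Psi_{N,N'}$ fixes $N\cap\beta$ pointwise, and $N'\in\mathcal T_\xi$ for all $\xi\in N\cap\beta$.

We show by induction on $\beta$ that $s\res\beta$ is a condition extending $r\res\beta$ and, in case (2), $p\res\beta$. A copy at $\beta$ with label $x\ne*$ has the form $(\beta,\Psi_{N',N''}(M))$. Here $N',N''\in\mathcal T_\beta$, and $(\beta,M)$ is a node of $r$ or of $p$ with label $x<\delta$. Every club in $\Psi_{N',N''}(M)[\dot G_\beta]$ agrees below $\delta$ with a club in $M[\dot G_\beta]$, by Lemma \ref{twins}. This gives clause (5).

In case (1) there are no new points. In case (2), the points that are new over $r$ are points of $p$, and these are settled. If $x\in X^s_\beta\setminus X^p_\beta$ and $y\in X^p_\beta$, then $y<\delta\le x$, so $x\notin\dot A^\beta_y$ is forced.
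\end{proof}

Let $N$ be a $\beta$-model and let $r\in\PP_\beta$ be $N$-marked. A \emph{residue} of $r$ is a $w\in\PP_\beta\cap N$ such that $\sigma(r)\subseteq w$ and every extension of $w$ in $\PP_\beta\cap N$ is compatible with $r$. The residues of $r$ form an open subset of $\PP_\beta\cap N$.

\begin{lemma}\label{residue}
Assume $(*)_\xi$ for all $\xi\le\beta$. Let $N$ and $r$ be as above, and let $G\subseteq\PP_\beta$ be a generic filter containing an $N$-marked condition.
\begin{enumerate}
\item If $r\in G$, then $r$ has a residue in $G$.
\item If $r$ has a residue in $G$ and $p\in G\cap N$, then some common extension of $r$ and $p$ has a residue in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose all extensions of $w$ in $\PP_\beta\cap N$ are compatible with $r$. Apply Lemma \ref{amalgam}(1) to a common extension of $w$ and $r$. It shows that $w$ has an extension including $\sigma(r)$, and by elementarity there is one in $N$. So the conditions that are residues of $r$ or incompatible with $r$ are dense in $\PP_\beta\cap N$.

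(2) Let $w\in\PP_\beta\cap N$ extend both $p$ and a residue of $r$, and let $r'\le w,r$. Applying (1) to a generic filter containing $r'$ gives a residue of $r'$ below $w$. Now use the genericity of $G\cap N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generic}]
Assume $(*)_\beta$ for all $\beta<\alpha$. Let $N$ be an $\alpha$-model of height $\delta$, let $q$ be $N$-marked, and let $\mathcal A$ be a maximal antichain of $\PP_\alpha\cap N$. We must show that $q$ is compatible with a member of $\mathcal A$.

By Lemmas \ref{basic}(4) and \ref{modelfacts}(2), $\mathcal A=\mathcal A'\cap N$ for some $\mathcal A'\in N$. By elementarity, $\mathcal A'$ is a maximal antichain of $\PP_\alpha$. Let $D$ be the set of conditions that extend a member of $\mathcal A'$. We may assume $q\in D$, and it suffices to find $p\in D\cap N$ compatible with $q$.

Fix a large regular $\chi$ and a continuous increasing chain $\langle R_\xi:\xi\le\delta\rangle$ of elementary submodels of $H(\chi)$ with these properties:
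\begin{itemize}
\item $N$, $q$ and the whole construction belong to $R_0$, and $\kappa\subseteq R_0$;
\item for $\xi<\delta$ we have $|R_\xi|<\delta$ and $\xi\subseteq R_\xi$, and all small subsets of $R_\xi$ belong to $R_{\xi+1}$.
\end{itemize}
If $\rho\le\delta$ is the height of a model, then $R_\rho$ contains all its small subsets. If a condition belongs to $R_\xi$, then so do its points.

By Lemma \ref{modelfacts}, there is a $\lambda$-sequence $\RR\in N$ with $\RR(\xi)=R_\xi\cap N$ for all $\xi<\delta$. It follows that
\begin{equation}\label{capture}
R_{\delta_M}\cap N\subseteq M\quad\text{if $M=N$, or if $M\in N$ is a model with }\RR\in M.
\end{equation}

Let $\eta\in N\cap(\alpha+1)$. A \emph{good pair in $\PP_\eta$} is a pair $(p,r)$ such that:
\begin{itemize}
\item $p\in\PP_\eta\cap N$, $r\in\PP_\eta\cap R_\delta$ is $N$-marked, and $\sigma(r)\subseteq p$;
\item for every point $(\beta,x)$ of $p$ that $r$ does not settle, $p$ has a node $(\beta,M)$ with label $x$ such that $\RR\in M$ and $r\in R_{\delta_M}$.
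\end{itemize}
We call the points in the second clause the \emph{unsettled} points of the pair.

\begin{claim}\label{start}
There is $p\in D\cap N$ such that $(p,q)$ is a good pair.
\end{claim}

\begin{proof}
The set $B=\{\beta\in N:X^q_\beta\ne\emptyset\}$ is small, so $B\in N$. Consider the following statement.
\begin{quote}
Some $p\in D$ includes $\sigma(q)$, and every point $(\beta,x)$ of $p$ with $\beta\in B$ either is a point of $\sigma(q)$, or comes from a node $(\beta,M)$ with $\RR\in M$.
\end{quote}
The extension of $q$ given by Lemma \ref{amalgam}(1) is a witness. Indeed, a point at $\beta\in B$ of height above $\delta$ comes from a node whose model contains $N$, by clauses (2) and (3) of Definition \ref{condition}.

All parameters of the statement are in $N$, so there is a witness $p\in N$. The condition $q$ settles the points of $\sigma(q)$, and vacuously settles the points of $p$ at coordinates outside $B$. Since $q\in R_0$, the pair $(p,q)$ is good.
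\end{proof}

It remains to show that the two members of a good pair are compatible. The next two claims share the following setting:
\begin{itemize}
\item $\beta\in N\cap\alpha$, and $G\subseteq\PP_\beta$ is a generic filter containing an $N$-marked condition;
\item $p\in G\cap N$;
\item either $M^+=N$, or $M^+\in N$ is a $\beta$-model such that $\RR\in M^+$ and $p$ is $M^+$-marked;
\item $\rho=\delta_{M^+}$, and $\beta\in R_\rho$.
\end{itemize}

\begin{claim}\label{select}
Let $E\in R_\rho$ be a set of $N$-marked conditions in $\PP_\beta$. If some member of $E$ has a residue in $G$, then so does some member of $E\cap R_\rho$.
\end{claim}

\begin{proof}
Take an antichain that is maximal among the residues of members of $E$, and list it as $\langle w_i:i<\delta\rangle$, with repetitions if necessary. Choose $e_i\in E$ with residue $w_i$, and a $\lambda$-sequence $\vec w\in N$ extending $\langle w_i:i<\delta\rangle$. By elementarity we may take all these sequences in $R_\rho$. Then $\vec w\in M^+$ by \eqref{capture}.

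The range of $\vec w$ is an antichain of $\PP_\beta$. It meets $G$, because $G\cap N$ is generic. By $(*)_\beta$ for $M^+$, it meets $G$ inside $M^+$. So $w_i\in G$ for some $i<\rho$, and $e_i\in R_\rho$.
\end{proof}

\begin{claim}\label{fusion}
Suppose $r\in\PP_\beta\cap R_\rho$ is $N$-marked and has a residue in $G$. Then there is a good pair $(p^*,r^*)$ in $\PP_\beta$ such that $p^*\le p$, $r^*\le r$, $r^*\in R_\rho$, and all unsettled points have height greater than $\rho$.
\end{claim}

\begin{proof}
We build decreasing sequences $p_k\in G\cap N$ and $r_k\in R_\rho$, starting from $p$ and $r$, such that each $r_k$ has a residue in $G$.

Let $t_k$ be the set of points $(\xi,x)$ of $p_k$ with $\xi\in R_\rho$ and $x<\rho$. It is small, so $t_k\in R_\rho$. Let $E$ be the set of extensions of $r_k$ that have all members of $t_k$ as points. By Lemma \ref{residue}(2) and Claim \ref{select}, some $r_{k+1}\in E\cap R_\rho$ has a residue in $G$. Let $p_{k+1}\in G\cap N$ extend $p_k$ and this residue.

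Both sequences are in $V$. Let $p^*$ and $r^*$ be their unions. Then $p^*\in N$, $r^*\in R_\rho$, and $\sigma(r^*)\subseteq p^*$.

Suppose $r^*$ does not settle a point $(\xi,x)$ of $p^*$. Then $X^{r^*}_\xi\ne\emptyset$, so $\xi\in R_\rho\cap N\subseteq M^+$. Also $x\ge\rho$, since otherwise $(\xi,x)$ would be a point of $r^*$. Hence $M^+\ne N$, and $(\xi,M^+)$ is a node of $p^*$ with label $*$. By clauses (2) and (3) of Definition \ref{condition}, the height of $(\xi,x)$ exceeds $\rho$, and $x$ labels a node at $\xi$ whose model contains $M^+$. That model contains $\RR$, as required.
\end{proof}

The next claim is the only place where suitability is used.

\begin{claim}\label{avoid}
Let $(p,r)$ be a good pair and let $(\beta,x)$ be an unsettled point. Let $G\subseteq\PP_\beta$ be a generic filter containing $p\res\beta$ and $r\res\beta$. For $z<\delta$, put
$$E_z=\{r'\le r\res\beta: r'\Vdash z\notin\dot A^\beta_y\text{ for all }y\in X^r_\beta\}.$$
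Then some member of $E_x$ has a residue in $G$.
\end{claim}

\begin{proof}
Let $(\beta,M)$ be a node witnessing goodness for $(\beta,x)$. Then $r$ and $\beta$ belong to $R_{\delta_M}$. For each $z<\delta$, choose an antichain $W_z$ that is maximal among the residues of members of $E_z$. There are at most $\delta$ pairs $(\check z,w)$ with $w\in W_z$. By Lemma \ref{modelfacts}(2), they form the intersection with $N$ of a nice name $\dot Z\in N$ for a subset of $\lambda$. We may choose $\dot Z$ in $R_{\delta_M}$, so that $\dot Z\in M$.

Let $Z$, $A$ and $Y$ be the values of $\dot Z$, $\dot A^\beta$ and $\dot Y^\beta$. For $z<\delta$, we have $z\in Z$ if and only if some member of $E_z$ has a residue in $G$.

We show that $Y\setminus Z$ is nonstationary. Otherwise, fix $\gamma_0<\delta$ above $X^r_\beta\cap\delta$. The set $X=Y\setminus(Z\cup\gamma_0)$ is stationary and belongs to $N[G]$. It is not $Y$-covered, and by elementarity some $\gamma<\delta$ witnesses this. Now $b=X^r_\beta\setminus\delta$ is a small subset of $Y\setminus\gamma$. So some $z\in X\cap\gamma$ lies outside $A_y$ for all $y\in b$. Since $z\ge\gamma_0$, it also lies outside $A_y$ for the other $y\in X^r_\beta$. Thus $G$ meets $E_z$, and Lemma \ref{residue}(1) gives $z\in Z$. This contradicts $z\in X$.

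As $Y$ and $Z$ belong to $M[G]$, some club in $M[G]$ is disjoint from $Y\setminus Z$. Clause (5) of Definition \ref{condition} now gives $x\in Z$.
\end{proof}

\begin{claim}\label{compatible}
For every $\eta\in N\cap(\alpha+1)$, the members of a good pair in $\PP_\eta$ are compatible.
\end{claim}

\begin{proof}
We use induction on $\eta$. By Lemma \ref{amalgam}(2), it suffices to extend a given good pair, in both coordinates, to a good pair without unsettled points.

\smallskip
\emph{One step.} Let $(p,r)$ be good, and let $(\beta,x)$ be an unsettled point of least height, with witnessing node $(\beta,M)$. We find a good pair $(p',r')$ extending $(p,r)$ whose unsettled points all have height greater than $\delta_M$.

Since $\beta\in R_{\delta_M}$ and $\delta_M$ is least, $(p\res\beta,r\res\beta)$ is a good pair in $\PP_\beta$. By the induction hypothesis, some generic filter $G\subseteq\PP_\beta$ contains both of its members.

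If $p$ has a node at $\beta$ of height above $\delta_M$, let $\rho$ be the least such height, and choose a node $(\beta,M^+)$ of height $\rho$ with $M\in M^+$. Otherwise let $M^+=N$ and $\rho=\delta$. We are in the setting of Claims \ref{select} and \ref{fusion}, with $p\res\beta$ in place of $p$. Moreover $x<\rho$, so the set $E_x$ of Claim \ref{avoid} belongs to $R_\rho$.

By Claims \ref{avoid} and \ref{select}, some member of $E_x\cap R_\rho$ has a residue in $G$. Apply Claim \ref{fusion} to it to get $(p^*,r^*)$. Put
$$p'=p^*\cup p,\qquad r'=r^*\cup r.$$
Then $p'\in N$, $r'\in R_\rho$, $\sigma(r')\subseteq p'$, and $r'$ settles $(\beta,x)$. It is enough to check that each point of $p'$ not settled by $r'$ has height at least $\rho$ and comes from a node whose model contains $\RR$.

For coordinates below $\beta$, this is given by Claim \ref{fusion}. Let $(\beta'',x'')$ be such a point with $\beta''\ge\beta$. It is an unsettled point of $(p,r)$ different from $(\beta,x)$, with a witnessing node $(\beta'',M'')$. We have $\delta_{M''}\ge\delta_M$, so $\beta\in M''$ by \eqref{capture}. Hence $(\beta,M'')$ is a node of $p$. Its label is $x''\ne x$ if $\beta''=\beta$, and is $*$ otherwise. Therefore $\delta_{M''}\ne\delta_M$, and so $\delta_{M''}\ge\rho$.

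\smallskip
\emph{Iterating the step.} In $V$, build a decreasing sequence of good pairs $(p_\nu,r_\nu)$ for $\nu<\kappa$, for as long as there are unsettled points. At successor stages take one step, and at limit stages take unions.

Consider a limit stage $\nu$. A point that is settled by $r_\mu$ for cofinally many $\mu<\nu$ is settled by $r_\nu$. So an unsettled point of $(p_\nu,r_\nu)$, of height $\rho$ say, is unsettled at all sufficiently large earlier stages. Then $r_\mu\in R_\rho$ for these $\mu$, whence $r_\nu\in R_\rho$. Thus the limit pair is good. This also shows that the heights of the points treated at the successive stages are strictly increasing.

Suppose the construction runs through all $\nu<\kappa$. For limit $\nu$, the point treated at stage $\nu$ is a point of $p_\mu$ for some $\mu<\nu$. By the pressing down lemma, a single $p_\mu$ has $\kappa$ many points, which is impossible. So the construction stops at a pair without unsettled points.
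\end{proof}

Claims \ref{start} and \ref{compatible} complete the proof of $(*)_\alpha$.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}\label{completing}

Let $G\subseteq\PP_{\lambda^+}$ be generic, and put $G_\beta=G\cap\PP_\beta$. By the $\lambda^+$-chain condition, every subset of $\lambda$ in $V[G]$ belongs to $V[G_\beta]$ for some $\beta<\lambda^+$. Hence $\lambda=\kappa^+$ in $V[G]$. By directed closure, $\kappa$ is supercompact in $V[G]$ and in every $V[G_\beta]$.

\begin{lemma}\label{stages}
Let $\beta<\lambda^+$, and let $A$ be the value of $\dot A^\beta$.
\begin{enumerate}
\item $2^\kappa=\lambda$ holds in $V[G_\beta]$.
\item In $V[G]$ there is a set $F\subseteq\lambda$ of size $\lambda$ such that $F\cap A_y=\emptyset$ for all $y\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a subset of $\kappa$, choose a name $\tau\in H$ for it. By density there is a $\beta$-model $N$ with $\tau\in N$ such that $G_\beta$ contains an $N$-marked condition. By Lemma \ref{twins}, the subset is determined by $\pi_N(\tau)$ and the $\beta$-type of $N$. Both are elements of $V_\lambda$.

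(2) Let $X=\bigcup_{p\in G}X^p_\beta$. We first show that $X$ is unbounded. Given $p\in\PP_{\beta+1}$ and $\gamma<\lambda$, take a $\beta$-model $M$ containing $p$ and $\gamma$. There are fewer than $\lambda$ clubs in $M[\dot G_\beta]$. So some $M$-marked $p'\le p\res\beta$ forces some $x\ge\delta_M$ to belong to all of them and to $\dot Y^\beta$. Adding the node $(\beta,M)$ with label $x$ to $p'\cup p$ gives an extension of $p$.

If $p\in G$ and $y\in X^p_\beta$, then $X\cap A_y\subseteq X^p_\beta$. So $X\cap A_y$ is small for all $y\in X$. The free set theorem (see \cite{EHMR}) says that a set mapping on a set of size $\kappa^+$ whose values have size less than $\kappa$ has a free set of size $\kappa^+$. This gives $F\subseteq X$.
\end{proof}

\begin{proposition}\label{clique}
Suppose $\kappa$ is measurable and $2^\kappa=\kappa^+=\lambda$. Let $c:[\lambda]^2\to m+1$, and put $A_y=\{x<y:c(x,y)\ne0\}$. If there is no $Y$ such that $(A,Y)$ is suitable, then $c$ has a homogeneous set of order type $\kappa^{\omega+1}+1$ in a nonzero colour.
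\end{proposition}

\begin{proof}
Fix a nonprincipal $\kappa$-complete ultrafilter $U$ on $\kappa$. In this proof, stationary sets are understood to consist of ordinals of cofinality $\kappa$.

An \emph{$n$-array} is a function $t$ from the set of sequences in $\kappa$ of length at most $n$ into $\lambda$. Its \emph{tip} is $t(\emptyset)$, and it is \emph{in $Z$} if all its values are. Its subarrays are given by $t_s(u)=t(s^\frown u)$, and we write $t_i$ for $t_{\langle i\rangle}$. Index all arrays injectively by ordinals below $\lambda$. Let $|t|$ be the least ordinal above all values of $t$ and all indices of subarrays of $t$, including $t$ itself.

For $y>|t|$ we define $c(t,y)$ by recursion. For a $0$-array it is $c(\tip t,y)$. Otherwise it is the value of $c(t_i,y)$ for $U$-almost all $i$. By induction and $\kappa$-completeness:
\begin{itemize}
\item[$(\dagger)$] If $b$ is a small set of ordinals above $|t|$, and $t$ is in $\bigcup_{y\in b}A_y$, then $c(t,y)\ne0$ for some $y\in b$.
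\end{itemize}

A \emph{ladder of colour $l$ at $\delta$} is a sequence $\langle t^i:i<\kappa\rangle$ of arrays such that:
\begin{enumerate}
\item[(i)] $|t^i|<\delta$ and $c(t^i,\delta)=l$ for all $i$;
\item[(ii)] if $i<i'$, then all values of $t^{i'}$ are above $|t^i|$;
\item[(iii)] if $t$ is any array with $|t|<\delta$, then $|t|<\tip t^i$ and $c(t,\tip t^i)=c(t,\delta)$ for all sufficiently large $i$.
\end{enumerate}
Let $\mathcal S$ be a set of arrays. We say that $Z$ \emph{offers} $(\mathcal S,l)$ if there are $t\in\mathcal S$ in $Z$ and $y\in Z$ with $y>|t|$ and $c(t,y)=l$. The pair $(\mathcal S,l)$ is \emph{dense in $Y$} if every stationary subset of $Y$ offers it.

\begin{claim}\label{ladder}
Suppose $Y$ is stationary and $(\mathcal S_i,l)$ is dense in $Y$ for every $i<\kappa$. Then there is a ladder $\langle t^i:i<\kappa\rangle$ of colour $l$ at some $\delta\in Y$ such that each $t^i$ is a member of $\mathcal S_i$ in $Y$.
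\end{claim}

\begin{proof}
Take an elementary submodel $Q$ of a large $H(\chi)$ that contains all the data. Choose it of size $\kappa$, closed under small sequences, and with $\delta=Q\cap\lambda\in Y$. An array $t$ belongs to $Q$ if and only if $|t|<\delta$.

Suppose $Z\in Q$, $\delta\in Z\subseteq Y$, and $i<\kappa$. Let $Z'$ be the set of $y\in Z$ for which no $t\in\mathcal S_i$ in $Z$ satisfies $|t|<y$ and $c(t,y)=l$. Then $Z'$ does not offer $(\mathcal S_i,l)$, so it is nonstationary. As $Z'\in Q$, we get $\delta\notin Z'$. Hence some $t\in\mathcal S_i\cap Q$ in $Z$ satisfies $c(t,\delta)=l$.

List the arrays in $Q$ as $\langle u^j:j<\kappa\rangle$. Choose $t^i$ recursively by applying the last paragraph to the set of $y\in Y$ such that, for all $j<i$,
$$y>|t^j|,\qquad y>|u^j|,\qquad c(u^j,y)=c(u^j,\delta).$$
This set contains $\delta$, and it belongs to $Q$ by closure.
\end{proof}

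We define \emph{$\sigma$-blocks} for finite sequences $\sigma$ of nonzero colours. Every $0$-array is a $\emptyset$-block. An array $t$ is an $(l^\frown\sigma)$-block if $\langle t_i:i<\kappa\rangle$ is a ladder of colour $l$ at $\tip t$ consisting of $\sigma$-blocks.

\begin{claim}\label{blocks}
For every $n$ and every stationary $Y$, there is a $\sigma$-block in $Y$ for some $\sigma$ of length $n$.
\end{claim}

\begin{proof}
This is clear for $n=0$. Assume it for $n$, and let $Z$ be stationary. As $(A,Z)$ is not suitable, some stationary $X\subseteq Z$ is $Z$-covered. Take a $\sigma$-block $t$ in $X$ with $\sigma$ of length $n$. Cover $X\cap(|t|+1)$ using a small $b\subseteq Z$ above $|t|$. By $(\dagger)$, $Z$ offers the set of $\sigma$-blocks together with some $l\ne0$.

There are only finitely many such pairs $(\sigma,l)$. So one of the corresponding pairs is dense in some stationary subset of $Y$. Otherwise, shrinking $Y$ finitely many times would give a stationary set that offers none of them. Claim \ref{ladder} now yields an $(l^\frown\sigma)$-block in $Y$.
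\end{proof}

Let $\mathcal S^l_n$ be the set of $\sigma$-blocks for those $\sigma$ in which $l$ occurs at least $n$ times. We claim that there are $l\ne0$ and a stationary $Y$ such that $(\mathcal S^l_n,l)$ is dense in $Y$ for all $n$. If not, shrinking $m$ times gives a stationary $Z$ and an $n$ such that $Z$ offers $(\mathcal S^l_n,l)$ for no $l\ne0$. By Claim \ref{blocks}, there is a $\sigma$-block in $Z$ with $\sigma$ of length $mn+1$. Some $l$ occurs at least $n+1$ times in $\sigma$. Let $t$ be a subarray at the depth of the first occurrence of $l$. Then $t_0$ and $\tip t$ show that $Z$ offers $(\mathcal S^l_n,l)$, a contradiction.

Fix such $l$ and $Y$, and a sequence $\langle n_i:i<\kappa\rangle$ in which every natural number occurs cofinally often. By Claim \ref{ladder}, there is a ladder $\langle t^i:i<\kappa\rangle$ of colour $l$ at some $\delta$, with $t^i\in\mathcal S^l_{n_i}$. We extract the homogeneous set from it.

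Let $T$ be the tree consisting of $\emptyset$ and all $\langle i\rangle^\frown s$ with $s$ in the domain of $t^i$. For $u=\langle i\rangle^\frown s$, put $t_u=t^i_s$ and $x_u=\tip t_u$. Put $x_\emptyset=\delta$. If $v\in T$ is not terminal, then $\langle t_{v^\frown i}:i<\kappa\rangle$ is a ladder at $x_v$. We call its colour the \emph{colour of $v$}.

Write $u\prec v$ if $u$ properly extends $v$, or if $u$ branches off to the left of $v$. By (i) and (ii), $u\prec v$ implies $x_u<|t_u|<x_v$. Let $u\wedge v$ be the longest common initial segment of $u$ and $v$. Call a subtree $S\subseteq T$ \emph{linked} if $c(t_u,x_v)$ is the colour of $u\wedge v$ whenever $u\prec v$ are in $S$.

Suppose $S$ is small and linked, and $v\in S$ is not terminal in $T$. Then $S\cup\{v^\frown i\}$ is linked for $U$-almost all $i$, and for all large $i$ if $v=\emptyset$. To see this, take $i$ beyond the immediate successors of $v$ in $S$, and consider the three kinds of new pairs.
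\begin{itemize}
\item If $u\in S$ and $u\prec v^\frown i$, then $u\prec v$. By (iii), $c(t_u,x_{v^\frown i})=c(t_u,x_v)$ for all large $i$.
\item The pair $v^\frown i\prec v$ has the right colour by (i).
\item Any other $w\in S$ with $v^\frown i\prec w$ satisfies $v\prec w$, which is impossible if $v=\emptyset$. By definition, $c(t_{v^\frown i},x_w)=c(t_v,x_w)$ for $U$-almost all $i$.
\end{itemize}

Unions of chains of linked subtrees are linked. So, adding one node at a time, we can build in $\kappa$ steps a linked subtree $S$ with the following properties. Every nonterminal node of colour $l$ has $\kappa$ immediate successors in $S$, and every other nonterminal node has exactly one. Moreover, if $\langle i\rangle$ is the $(\omega\cdot\xi+n)$-th immediate successor of the root in $S$, then $n_i=n$.

Two terminal nodes of $S$ split at a node of colour $l$, and the root has colour $l$. Hence the ordinals $x_u$, for terminal $u\in S$, together with $\delta$, form a homogeneous set of colour $l$. The terminal nodes above $\langle i\rangle$ contribute an interval of order type at least $\kappa^{n_i}$. So the set has order type at least
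$$\Big(\sum_{n<\omega}\kappa^n\Big)\cdot\kappa+1=\kappa^{\omega+1}+1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c:[\lambda]^2\to m+1$ be in $V[G]$, and put $A_y=\{x<y:c(x,y)\ne0\}$. Choose $\beta<\lambda^+$ such that $c\in V[G_\beta]$ and $\Gamma(\beta)$ is a $\PP_\beta$-name with value $A$.

If $A$ is the first member of a suitable pair in $V[G_\beta]$, then $A$ is the value of $\dot A^\beta$. In that case Lemma \ref{stages}(2) gives a homogeneous set of size $\lambda$ in colour $0$. Otherwise Proposition \ref{clique} applies in $V[G_\beta]$, by Lemma \ref{stages}(1). The homogeneous set that it gives belongs to $V[G]$.
\end{proof}

\section{Optimality}\label{optimal}

We now prove Theorem \ref{bound}, in ZFC. The graphs combine Sierpi\'nski's colouring with the Milner--Rado decomposition of an ordinal. The coding of earlier functions into later ones is modelled on \cite{TV}, and its $\omega$-fold repetition on Shelah's non-uniformization argument in \cite[Appendix, \S3]{Sh}.

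Let $\kappa$ be uncountable and $\lambda=\kappa^+$. Suppose, towards a contradiction, that $\lambda\to(\lambda,\kappa^{\omega+1}+2)^2$.

First suppose $\kappa^{<\kappa}>\kappa$, and let $\theta<\kappa$ be least with $|{}^\theta\kappa|>\kappa$. The lexicographic order on ${}^\theta\kappa$ has no increasing sequence of length $\lambda$ and no decreasing sequence of length $\theta^+$. So Sierpi\'nski's colouring shows $\lambda\nrightarrow(\lambda,\theta^+)^2$, a contradiction. We may thus assume $\kappa^{<\kappa}=\kappa$. In particular, $\kappa$ is regular.

We use the length of a walk (see \cite{Walks}). For limit $y<\lambda$ fix a club $C_y\subseteq y$ of order type at most $\kappa$, and let $C_{y+1}=\{y\}$. Put $\rho(y,y)=0$, and $\rho(x,y)=\rho(x,\min(C_y\setminus x))+1$ for $x<y$. We need four facts.
\begin{enumerate}
\item[(W1)] $\{x\le y:\rho(x,y)\le n\}$ has order type at most $\kappa^n+1$.
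\item[(W2)] If $\delta<\alpha$ and $\delta$ has cofinality $\kappa$, then there is $\ell(\delta,\alpha)<\delta$ such that $\rho(x,\alpha)=\rho(x,\delta)+\rho(\delta,\alpha)$ whenever $\ell(\delta,\alpha)<x\le\delta$.
\item[(W3)] If $X\subseteq\lambda$ is unbounded and $m<\omega$, then for all sufficiently large $y<\lambda$ there are unboundedly many $\alpha\in X$ with $\rho(y,\alpha)>m$.
\item[(W4)] There are injections $e_\alpha:\alpha+1\to\kappa$, for $\alpha<\lambda$, such that $\{e_\alpha\res\beta:\beta\le\alpha<\lambda\}$ has size at most $\kappa$ for each $\beta<\lambda$.
\end{enumerate}
Fact (W1) follows by induction on $n$. For (W2), note that $C_z\cap\delta$ is bounded in $\delta$ for each $z>\delta$ on the walk from $\alpha$ to $\delta$. If (W3) failed, we could take a set of counterexamples $y$ of order type $\kappa^\omega$. Any large enough $\alpha\in X$ would then contradict (W1). Fact (W4) is the standard construction of a special $\kappa^+$-Aronszajn tree from $\kappa^{<\kappa}=\kappa$ (see \cite{Walks}).

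For distinct $s,s'\in{}^\kappa\kappa$, let $\Delta(s,s')$ be the least $i$ with $s(i)\ne s'(i)$.

\begin{lemma}\label{splitting}
Let $s_\alpha\in{}^\kappa\kappa$, for $\alpha<\lambda$, be distinct. Let $k:[\lambda]^2\to\omega$ be such that $k(\alpha,\alpha')$ depends only on $s_\alpha\res(i+1)$ and $s_{\alpha'}\res(i+1)$, where $i=\Delta(s_\alpha,s_{\alpha'})$. Then $k$ is bounded on $[X]^2$ for some unbounded $X\subseteq\lambda$.
\end{lemma}

\begin{proof}
Join $x<y$ if $s_x<_{\rm lex}s_y$ and $\rho(x,y)\le k(x,y)$.

Suppose $K\cup\{y,y'\}$ is a clique with $K<y<y'$. For $x\in K$, let $t_x=s_x\res(i+1)$, where $i=\Delta(s_x,s_{y'})$. We have $i\le\Delta(s_y,s_{y'})$ and $s_x(i)<s_{y'}(i)$. So there are fewer than $\kappa$ values $t_x$, and they divide $K$ into intervals. On each interval $k(x,y')$ is constant, so by (W1) the interval has order type less than $\kappa^\omega$. Hence $K$ has order type less than $\kappa^{\omega+1}$.

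By our assumption, there is an independent set $I$ of size $\lambda$. For $t\in{}^{<\kappa}\kappa$, put $I_t=\{\alpha\in I:t\subseteq s_\alpha\}$, and call $t$ \emph{large} if $|I_t|=\lambda$. Choose $\delta<\lambda$ of cofinality $\kappa$ in which every $I_t\cap\delta$ with $t$ large is unbounded. For large $t$, let $a(t)$ be the least $n$ such that $\{x\in I_t\cap\delta:\rho(x,\delta)\le n\}$ is unbounded in $\delta$.

For all but $\kappa$ many $\alpha\in I$, every $s_\alpha\res i$ is large. For these $\alpha$ the sequence $\langle a(s_\alpha\res i):i<\kappa\rangle$ is nondecreasing, and so it is bounded. Choose an unbounded set $X$ of such $\alpha>\delta$ with a common bound $a$ and a common value $b=\rho(\delta,\alpha)$.

Let $\alpha,\alpha'\in X$ with $s_\alpha<_{\rm lex}s_{\alpha'}$, and put $t=s_\alpha\res(\Delta(s_\alpha,s_{\alpha'})+1)$. By (W2), some $x\in I_t\cap\delta$ has $\rho(x,\alpha')\le a+b$. Since $x$ and $\alpha'$ are not joined, $k(\alpha,\alpha')=k(x,\alpha')<a+b$.
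\end{proof}

We define sequences $\langle r^n_y:y<\lambda\rangle$ of distinct members of ${}^\kappa\kappa$ by recursion on $n$. The first is arbitrary.

Suppose the $n$-th is given. For $\alpha<\lambda$ and $i<\kappa$, let $s_\alpha(i)<\kappa$ code the sequence that lists the triples
$$\big(e_\alpha(\beta),\ \rho(\beta,\alpha),\ r^n_\beta\res(i+1)\big),$$
for those $\beta\le\alpha$ with $e_\alpha(\beta)\le i$, in increasing order of $\beta$. We use one injective coding for all $\alpha$ and $i$. The function $s_\alpha$ determines $r^n_\alpha$, so the $s_\alpha$ are distinct.

Given $\alpha\ne\alpha'$, put $i=\Delta(s_\alpha,s_{\alpha'})$. Call $\beta\le\alpha$ \emph{unmatched} if $e_\alpha(\beta)\le i$ and there is no $\beta'\le\alpha'$ with
$$e_{\alpha'}(\beta')=e_\alpha(\beta)\quad\text{and}\quad r^n_{\beta'}\res(i+1)=r^n_\beta\res(i+1).$$
Let $k_0(\alpha,\alpha')=\rho(\beta,\alpha)$ for the least unmatched $\beta$, or $0$ if there is none. This number can be read from $s_\alpha(i)$ and $s_{\alpha'}(i)$.

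Apply Lemma \ref{splitting} to the maximum of $k_0(\alpha,\alpha')$ and $k_0(\alpha',\alpha)$. We obtain an unbounded set $X_n$ on whose pairs $k_0$ is at most some $m_n$. By (W3), there is an injection $\alpha_n:\lambda\to X_n$ such that $\alpha_n(y)>y$ for all $y$, and $\rho(y,\alpha_n(y))>m_n$ for all sufficiently large $y$. Put $r^{n+1}_y=s_{\alpha_n(y)}$.

Now consider the ordinals $y<\lambda$ of cofinality $\kappa$ that are sufficiently large for every $n$. Associate with $y$ the following objects, for all $n<\omega$:
$$\ell_n=\ell(y,\alpha_n(y)),\quad e_{\alpha_n(y)}\res(\ell_n+1),\quad \nu_n=e_{\alpha_n(y)}(y),\quad r^n_y\res(\nu_n+1).$$
By the pressing down lemma, $\sup_n\ell_n$ is constant on a stationary set. By (W4) and $\kappa^{<\kappa}=\kappa$, there are only $\kappa$ possibilities for the associated objects on that set. So two such ordinals $y\ne y'$ have the same objects. Put $i_n=\Delta(r^n_y,r^n_{y'})$, and note that $i_n>\nu_n$.

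Fix $n$, and let $\alpha=\alpha_n(y)$ and $\alpha'=\alpha_n(y')$. At stage $n$ of the recursion, $s_\alpha(i_n)$ and $s_{\alpha'}(i_n)$ differ in their triples with first entry $\nu_n$. Hence $i_{n+1}\le i_n$.

Suppose $i_{n+1}=i_n$. Then $y$ is unmatched for $(\alpha,\alpha')$. No $\beta\le\ell_n$ is unmatched, since $e_\alpha$ and $e_{\alpha'}$ agree up to $\ell_n$. So the least unmatched $\beta$ satisfies $\ell_n<\beta\le y$. By (W2),
$$k_0(\alpha,\alpha')=\rho(\beta,\alpha)\ge\rho(y,\alpha)>m_n,$$
contrary to the choice of $X_n$.

Therefore $i_{n+1}<i_n$ for all $n$. This contradiction proves Theorem \ref{bound}. \qed

\end{document}
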